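\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\os}{\mathrm o}
\newcommand{\ns}{\mathrm n}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\rk}[1]{\medskip\noindent\textbf{#1}\quad}

\begin{document}

\title[Non-semisimple TQFTs and Seifert manifolds]{Non-semisimple $(2+1)$--dimensional TQFTs and their invariants of Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

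\begin{abstract}
We construct $(2+1)$--dimensional TQFTs which are not direct sums of Reshetikhin--Turaev theories and do not extend to circles. They satisfy Atiyah's axioms without modification and take values in finite-dimensional complex vector spaces. Every local commutative Frobenius algebra of dimension at least two is the algebra of the $2$--sphere in such a theory. The theories occur in continuous families, and their invariants of closed $3$--manifolds are given by orders of twisted homology groups. Hansen's formula for the Reshetikhin--Turaev invariants of Seifert manifolds with non-orientable base shows that the new invariants are not linear combinations of Reshetikhin--Turaev invariants.

\medskip
\noindent\textbf{AMS Classification}\quad 57R56; 57K16, 18M20

\noindent\textbf{Keywords}\quad TQFT, modular category, Frobenius algebra, Seifert manifold, twisted homology
\end{abstract}

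\maketitle

\section{Introduction}

One of the basic questions about topological quantum field theories is how far the axioms of Atiyah \cite{At} pin down the examples. In this paper a TQFT is meant in the strict sense of these axioms. It is a symmetric monoidal functor $Z$ from the category of closed oriented surfaces and all oriented $3$--dimensional cobordisms to the category of finite-dimensional complex vector spaces. The space $Z(S^2)$ is then a commutative Frobenius algebra. Sawin \cite{Sa} showed that $Z$ splits as a direct sum according to the local factors of this algebra, and that these factors are one-dimensional if $Z$ is unitary. One dimension lower, every commutative Frobenius algebra belongs to a theory, whether or not it is semisimple. In dimension $2+1$ the standard examples are the Reshetikhin--Turaev (RT) theories of anomaly free modular categories \cite{RT}, \cite{Tu} and their direct sums, and for these $Z(S^2)$ is semisimple. To our knowledge it has been an open problem whether there are any others.

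There are no others among the theories which extend to $1$--manifolds with values in Cauchy complete linear categories. Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV} classified such theories by modular categories, and Lim \cite{Li} recently identified them with extended RT--theories. Without the extension much less is known. Juh\'asz \cite{Ju} translated the notion of a $(2+1)$--dimensional TQFT into an algebraic structure. He also found many theories that do not extend, but these are only lax monoidal: the map $Z(\Sigma)\otimes Z(\Sigma')\to Z(\Sigma\sqcup\Sigma')$ is not required to be invertible.

Non-semisimple theories have been constructed by many authors, and each construction gives up one of the axioms. Frohman and Nicas \cite{FN} obtained the Alexander polynomial from intersection theory on spaces of flat $U(1)$--connections, working with connected surfaces; see also \cite{Do}, and \cite{FM} for twisted coefficients. The invariants of Lyubashenko \cite{Ly} for non-semisimple modular categories vanish on $S^1\times S^2$, which is impossible in a non-zero TQFT. Kerler \cite{Ke} traced this to an anomaly that appears when a gluing creates a loop. The theories of \cite{BCGP} and \cite{DGGPR} are defined on admissible cobordisms only, and the derived theories of \cite{Ne} on a non-compact cobordism category. The theory of Rozansky and Witten \cite{RW} has nilpotent elements in $Z(S^2)$, but its state spaces are super vector spaces with non-zero odd part.

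We show that the answer to the problem is yes. For every local commutative Frobenius algebra $(R,\ep)$ of dimension $m\ge2$ we construct a TQFT $Z_R$ with $Z_R(S^2)\cong R$, cf.\ Theorem~\ref{main}. Its value on a closed connected $3$--manifold is
\[
Z_R(M)=\ep(1)\,\bigl(\ord H_1(M;\Z)\bigr)^2+m\sum_{\rho}\bigl(\ord H_1(M;\Z_\rho)\bigr)^2 .
\]
Here $\rho$ runs through the surjections $\pi_1(M)\to\{\pm1\}$, and $\ord$ denotes the order of a group if it is finite and $0$ otherwise. The theories $Z_R$ are not direct sums of RT--theories and do not extend to circles, cf.\ Corollary~\ref{notRT}. They determine completely which algebras occur as $Z(S^2)$, cf.\ Corollary~\ref{algebras}. They also lack the finiteness properties familiar from modular categories. The group $SL(2,\Z)$ acts faithfully on $Z_R(S^1\times S^1)$, and there is a one-parameter family of pairwise non-isomorphic TQFTs whose state spaces have the same dimensions, cf.\ Corollary~\ref{family}.

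Hansen \cite{Ha} calculated the RT--invariants of Seifert manifolds. That calculation takes place in the state space of the torus, where the fibration acts diagonally and each exceptional fiber contributes a vector obtained from the action of $SL(2,\Z)$. The same reduction is available in any TQFT, and it shows that the torus algebra must have a semisimple part even when $Z(S^2)$ has none. Our construction adds to the theory of Frohman and Nicas sectors in which the fiber has holonomy $-1$. Hansen's formula for non-orientable base separates $Z_R$ from all RT--invariants.

Three further ingredients are borrowed. The operators built from flat connections are twisted versions of those in \cite{FN}. The sum over bundles with finite structure group goes back to Dijkgraaf and Witten \cite{DW}, see \cite{FQ}, \cite{SW}. The model behind the construction, on which no proof depends, is the Rozansky--Witten theory of a complex torus divided by $-1$. The new points are an algebraic factor which exactly cancels Kerler's anomaly in all sectors, and the observation that the sum over bundles then removes every odd vector.

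The sections are arranged as follows. Sect.~\ref{sec-Seifert} treats Seifert manifolds in an arbitrary TQFT. Sect.~\ref{sec-bundles} fixes notation for bundles and flat connections. In Sect.~\ref{sec-TQFT} we define $Z_R$ and prove the main theorem, using a gluing formula which is derived in Sect.~\ref{sec-gluing}. In Sect.~\ref{sec-invariants} we calculate invariants of Seifert manifolds and compare them with the RT--invariants. Sect.~\ref{sec-case} looks more closely at the smallest algebra. An appendix explains the sum over bundles.

\section{Frobenius algebras and Seifert manifolds}\label{sec-Seifert}

Manifolds are compact and oriented, and $\Sigma_g$ is the closed connected surface of genus $g$. The category of super vector spaces carries the Koszul symmetry, and $\str$ is the supertrace.

\rk{Local Frobenius algebras}
Let $B$ be a commutative Frobenius algebra in super vector spaces, with product $\mu$, coproduct $\Delta$ and even trace form $\tr$. The purely even case is included. We call $B$ \emph{local} if there is an algebra homomorphism $\chi\colon B\to\C$ with nilpotent kernel. In that case we define an even element $s\in B$ by
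\[
\tr(sb)=\chi(b),\qquad b\in B .
\]
Both $\chi$ and $s$ are fixed by every automorphism $\gamma$ of the Frobenius algebra $B$. We put $h_\gamma=\mu(\gamma\otimes\id)\Delta(1)$. Thus $h_{\id}$ is the handle element of $B$.

\begin{lem}\label{socle}
Let $B$ be local with $\dim B>1$. Then
\[
sb=\chi(b)s,\qquad \chi(s)=0,\qquad s^2=0,\qquad \Delta(s)=s\otimes s,\qquad h_\gamma=\str(\gamma)\,s .
\]
\end{lem}

\begin{proof}
The identity $\tr(sbb')=\chi(b)\chi(b')$ gives the first and the fourth formula. If $\chi(s)\neq0$, then $s$ is invertible and the first formula gives $\ker\chi=0$. This is excluded, so $\chi(s)=0$ and $s^2=0$. Let $L_b$ be multiplication by $b$. Then $\tr(h_\gamma b)=\str(L_b\gamma)$. If $\chi(b)=0$, the map $L_b\gamma$ is nilpotent, because $\ker\chi$ is a $\gamma$--stable nilpotent ideal. Hence $\tr(h_\gamma b)=\str(\gamma)\chi(b)$ for all $b$.
\end{proof}

\rk{The torus algebra}
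Let $Z$ be a TQFT. Taking products with $S^1$ turns $Z$ into a $2$--dimensional theory, so $A=Z(S^1\times S^1)$ is a commutative Frobenius algebra. Let $H$ be its handle element. We write Seifert invariants as in \cite[Sect.~2]{Ha}. Removing neighborhoods of the exceptional fibers gives
\begin{equation}\label{eq:Seifert}
Z\bigl(\{\os;g;(\alpha_1,\beta_1),\dots,(\alpha_n,\beta_n)\}\bigr)=\tr(H^g u_1\cdots u_n),
\end{equation}
where $u_j\in A$ is the vector of a solid torus attached according to $(\alpha_j,\beta_j)$.

For a modular category, $A$ has a basis of idempotents indexed by the simple objects $j$. In this basis \eqref{eq:Seifert} becomes the first formula of \cite[Theorem 4.1]{Ha}, up to the anomaly. The same theorem covers non-orientable base. For the circle bundle $(\ns;1\,|\,b)$ over $\mathbb{R}P^2$ it states that
\begin{equation}\label{eq:Hansen}
\tau(\ns;1\,|\,b)=\mathcal D^{-1}\sum_{j=j^*}\nu_j\,v_j^{-b}\dim(j).
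\end{equation}
Here $\tau$ is the RT--invariant, $\mathcal D$ is the chosen square root of the global dimension, the $v_j$ are the twists, and the $\nu_j$ are signs. By Vafa's theorem \cite{Va}, \cite[Theorem 3.1.19]{BK}, the twists of a complex modular category are roots of unity. So we have:

\begin{lem}\label{periodic}
For every modular category over $\C$ the function $b\mapsto\tau(\ns;1\,|\,b)$ is periodic.\qed
\end{lem}

Part of the diagonal form of \eqref{eq:Seifert} survives in every TQFT.

\begin{lem}\label{Verlinde}
Assume that $Z(S^2)\ne0$. Let $e_1,\dots,e_r$ be the idempotents of the one-dimensional local factors of $A$, and let $w_j=\tr(e_j)$. Then $r\ge1$, and
\[
\dim Z(\Sigma_g)=\sum_{j=1}^r w_j^{1-g},\qquad g\ge2 .
\]
\end{lem}

\begin{proof}
We have $\dim Z(\Sigma_g)=Z(\Sigma_g\times S^1)=\tr(H^g)$. By Lemma~\ref{socle}, the component of $H$ in a local factor of dimension greater than one has square zero. Its component in $\C e_j$ is $w_j^{-1}e_j$. This proves the formula. The trace form of $Z(S^2)$ is non-zero, and a Heegaard splitting of $S^3$ factors it through $Z(\Sigma_g)$. Hence $Z(\Sigma_g)\ne0$ and $r\ge1$.
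\end{proof}

\begin{rem}
Lemma~\ref{Verlinde} can be compared with what follows. The invariant of Frohman and Nicas vanishes on $\Sigma_g\times S^1$, so their theory has nothing to supply the idempotents $e_j$. If the fiber has holonomy $-1$, however, the twisted homology of $\Sigma_g\times S^1$ is finite, and its order is exponential in $g$. Our construction includes such sectors. Their multiplicity is dictated by the equation $Z(S^2\times S^1)=\dim Z(S^2)$.
\end{rem}

\section{Bundles and flat connections}\label{sec-bundles}

This section collects notation and two lemmas for later use.

\rk{Bundles}
Throughout, $G=\{\pm1,\pm i\}$, and a \emph{bundle} is a principal $G$--bundle. A bundle $P$ on a connected manifold $Y$ is classified by its holonomy $\rho\colon\pi_1(Y)\to G$, and its automorphism group is $G$. We call $P$ \emph{plain}, \emph{twisted} or \emph{full} according to whether the image of $\rho$ is $\{1\}$, $\{\pm1\}$ or $G$. The same words are applied to $Y$ when $P$ is understood, and restrictions of $P$ are again denoted $P$. For an arbitrary $Y$ we let $t(Y)$ be the number of components which are not plain. If $\rho$ takes values in $\{\pm1\}$, then $\Z_\rho$ is the corresponding local system with fiber $\Z$.

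\rk{Groups of flat connections}
Let $G$ act on the elliptic curve $E=\C/\Z[i]$ by multiplication, and put
\[
T^k(Y)=H^k(Y;P\times_GE).
\]
Simplicial cochains with these coefficients form a complex of complex tori and holomorphic homomorphisms. So $T^k(Y)$ is a compact abelian complex Lie group, possibly disconnected, with Lie algebra $H^k(Y;P\times_G\C)$. It is canonically oriented and has even real dimension. The maps in Mayer--Vietoris sequences are holomorphic homomorphisms.

For connected $Y$, the group $T^0(Y)$ is the subgroup of $E$ fixed by the holonomy. It is $E$ if $Y$ is plain and is finite otherwise. If $Y$ is twisted, it has order $4$. If $Y$ is not full, then the divisibility of $E$ gives
\begin{equation}\label{eq:T1}
T^1(Y)\cong\Hom(H_1(Y;\Z_\rho),E).
\end{equation}

\begin{lem}\label{surfaces}
We have $T^1(\Sigma_g)\cong E^{2g}$ in the plain case and $T^1(\Sigma_g)\cong E^{2g-2}\times(\Z/2)^2$ in the twisted case. In both cases the automorphism $-1$ of $P$ acts on $H^d(T^1(\Sigma_g);\C)$ as $(-1)^d$.
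\end{lem}

\begin{proof}
In the twisted case $H_2(\Sigma_g;\Z_\rho)=0$ and $H^2(\Sigma_g;\Z_\rho)\cong H_0(\Sigma_g;\Z_\rho)=\Z/2$. The Euler characteristic and the universal coefficient theorem then give
\begin{equation}\label{eq:H1surface}
H_1(\Sigma_g;\Z_\rho)\cong\Z^{2g-2}\oplus\Z/2 .
\end{equation}
The first claim now follows from \eqref{eq:T1}. The automorphism $-1$ acts on $T^1(\Sigma_g)$ by inversion. This preserves each component, and on each component it is the inversion of a torus.
\end{proof}

\rk{Correspondences}
Let $T_0\xleftarrow{p}C\xrightarrow{q}T_1$ be homomorphisms of compact abelian complex Lie groups. We let
\[
[C]=q_!\,p^*\colon H^*(T_0;\C)\to H^*(T_1;\C),
\]
where $q_!$ is the Gysin map. Equivalently,
\begin{equation}\label{eq:Gysin}
\int_{T_1}([C]x)\,y=\int_C p^*x\;q^*y .
\end{equation}
All real dimensions are even. So $[C]$ is an even map of super vector spaces, and products of correspondences go to tensor products without additional signs. If $T_0=T_1=0$, then $[C]=\ord C$.

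\begin{lem}\label{correspondences}
Let $T_1\xleftarrow{p'}C'\xrightarrow{q'}T_2$ be a second correspondence, and let $\delta=q-p'\colon C\times C'\to T_1$.
\begin{enumerate}
\item[(a)] If $\ker p\cap\ker q$ has positive dimension, then $[C]=0$.
\item[(b)] If $D\to C$ is a surjective homomorphism with finite kernel of order $n$, then $[D]=n[C]$.
\item[(c)] If $\coker\delta$ is finite, then $[C'][C]=[\ker\delta]$.
\item[(d)] If $\coker\delta$ has positive dimension, then $[C'][C]=0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) the integrand on the right of \eqref{eq:Gysin} is pulled back from a group of smaller dimension. Part (b) also follows from \eqref{eq:Gysin}, since $D\to C$ is an orientation preserving covering of degree $n$. In (c) the map $\delta$ is a submersion, so $q$ and $p'$ are transverse, with fiber product $\ker\delta$. The claim is then base change for Gysin maps, all orientations being the complex ones. For (d), choose a point $a$ in the identity component of $T_1$ which is not in the image of $\delta$. The map $q+a$ is homotopic to $q$, and its image misses that of $p'$. Hence $p'^*q_!=0$.
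\end{proof}

\section{The TQFT of a local Frobenius algebra}\label{sec-TQFT}

In this section $(R,\ep)$ is a fixed purely even, local, commutative Frobenius algebra over $\C$, and $m=\dim R\ge2$.

\begin{thm}\label{main}
There is a TQFT $Z_R$ such that $Z_R(S^2)$ is isomorphic to $(R,\ep)$ as a Frobenius algebra. The invariant of a closed connected $3$--manifold $M$ is
\begin{equation}\label{eq:closed}
Z_R(M)=\ep(1)\,\bigl(\ord H_1(M;\Z)\bigr)^2+m\sum_{\rho}\bigl(\ord H_1(M;\Z_\rho)\bigr)^2,
\end{equation}
where the sum is over the surjections $\rho\colon\pi_1(M)\to\{\pm1\}$. The state spaces have dimension
\begin{equation}\label{eq:dimension}
\dim Z_R(\Sigma_g)=\begin{cases}64^g\,m,&g\ne1,\\112\,m,&g=1,\end{cases}
\end{equation}
and $Z_R(\Sigma_g)$ contains $H_1(\Sigma_g;\C)$ as a representation of the mapping class group.
\end{thm}

\rk{Preliminaries}
The proof needs three definitions.

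\medskip\noindent\textbf{1)} We first enlarge $R$. Let $\chi\colon R\to\C$ be the augmentation, and define $s\in R$ by $4\ep(sr)=\chi(r)$. Let $N=N_0\oplus N_1$ be a super vector space with an even form $\langle\,,\rangle$ and an action of $G$, given as follows. The even part is $N_0=\C^m$ with the standard symmetric form, and $i\in G$ acts on it as $-1$. The odd part $N_1$ is the sum of $m$ copies of the symplectic plane $\C^2$, and $i$ acts on each copy as the rotation by $\pi/2$. On $B=R\oplus N$ we put
\[
(r+x)(r'+x')=rr'+\langle x,x'\rangle s+\chi(r)x'+\chi(r')x,\qquad \tr(r+x)=4\ep(r).
\]
By Lemma~\ref{socle} we have $rs=\chi(r)s$ and $\chi(s)=0$. So products of three elements of $N$ vanish, and the product is associative. It is supercommutative. The pairing $\tr(bb')$ is the orthogonal sum of non-degenerate pairings on $R$ and $N$. Thus $B$ is a local commutative Frobenius algebra in super vector spaces, with $\chi$ extended by zero on $N$ and with the same element $s$.

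The group $G$ acts on $B$ by automorphisms, with $B^G=R$, and $-1\in G$ acts as the parity operator. The supertraces on $B$ are
\begin{equation}\label{eq:str}
\str(1)=\str(\pm i)=0,\qquad \str(-1)=4m .
\end{equation}
For an even $b\in B$, let $\Sp_{k,l}(b)\colon B^{\otimes k}\to B^{\otimes l}$ be the map which multiplies its $k$ inputs and $b$ and then applies the iterated coproduct, or $\tr$ if $l=0$. We call it a \emph{spider} with \emph{insertion} $b$. It is symmetric in its inputs and in its outputs.

\medskip\noindent\textbf{2)} Let $F$ be a $G$--set with $16m$ elements, each having stabilizer $\{\pm1\}$. For a bundle $P$ on a connected manifold $Y$, let $F(Y)$ be the set of sections of $P\times_GF$. It has $16m$ elements unless $Y$ is full, in which case it is empty.

Let $\Sigma$ be a closed connected surface with a bundle. If $\Sigma$ is plain, $U(\Sigma)$ is the space of locally constant sections of $P\times_GB$. A trivialization identifies it with $B$, and the vector $s$ and the covector $\chi$ do not depend on the trivialization. If $\Sigma$ is not plain, $U(\Sigma)$ is the even vector space with basis $F(\Sigma)$. For a disconnected surface we take the unordered tensor product over the components.

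Let $W\colon\Sigma_0\to\Sigma_1$ be a connected cobordism with a bundle. We define an even map $U(W)\colon U(\Sigma_0)\to U(\Sigma_1)$. If $W$ is plain, we trivialize $P$ and let $U(W)$ be the spider with insertion $1$. This is independent of the trivialization. If $W$ is not plain, we let
\begin{equation}\label{eq:labels}
U(W)=\sum_{f\in F(W)}\Bigl(\bigotimes_{S\subset\Sigma_1}x_S(f)\Bigr)\circ\Bigl(\bigotimes_{S\subset\Sigma_0}\xi_S(f)\Bigr),
\end{equation}
where $S$ runs through the components. For plain $S$ we put $x_S(f)=s$ and $\xi_S(f)=\chi$. For other $S$, the vector $x_S(f)$ is the basis vector $f|_S$, and $\xi_S(f)$ is the dual basis covector. In particular $U(W)=0$ if $W$ is full. For a disconnected cobordism we again take the tensor product.

\medskip\noindent\textbf{3)} Restriction to the boundary gives a correspondence $T^1(\Sigma_0)\leftarrow T^1(W)\to T^1(\Sigma_1)$. We write $[W]$ for $[T^1(W)]$ and define
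\begin{equation}\label{eq:equivariant}
V(\Sigma,P)=U(\Sigma)\otimes H^*(T^1(\Sigma);\C),\qquad
Z(W,P)=4^{\,t(\Sigma_0)-t(W)}\;U(W)\otimes[W].
\end{equation}
These spaces and even maps are natural with respect to diffeomorphisms and bundle isomorphisms. Disjoint unions go to tensor products of super vector spaces, and product cylinders go to identity maps.

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{gluing} below, the maps $Z(W,P)$ are compatible with gluing. Lemma~\ref{orbifold} then gives a symmetric monoidal functor $Z_R$ with values in super vector spaces, such that
\begin{equation}\label{eq:states}
Z_R(\Sigma_g)\cong\bigoplus_{[P]}V(\Sigma_g,P)^G,\qquad Z_R(M)=\frac14\sum_{[P]}Z(M,P)
\end{equation}
for closed connected $M$. The sums are over isomorphism classes of bundles.

We claim that all state spaces are even. If $\Sigma_g$ is full, then $V(\Sigma_g,P)=0$. Otherwise $-1\in G$ acts as the parity operator on $U(\Sigma_g)$. For plain $\Sigma_g$ this holds by the construction of $B$. For twisted $\Sigma_g$ it holds because $-1$ acts trivially on $F$. By Lemma~\ref{surfaces}, $-1$ also acts as the parity operator on $H^*(T^1(\Sigma_g);\C)$. Hence every $G$--invariant vector in $V(\Sigma_g,P)$ is even. The state spaces of disconnected surfaces are tensor products of these, and on even spaces the Koszul symmetry is the ordinary one. So $Z_R$ is a TQFT.

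We have $Z_R(S^2)=B^G=R$. The product is given by $S^3$ minus three balls. This cobordism has $T^1=0$, and the groupoid in \eqref{eq:sum} is equivalent to a point, so the product is that of $R$. The trace form is given by a ball with empty outgoing boundary. Its only bundle has four automorphisms, so the trace form is $\frac14\tr=\ep$.

For a finitely generated abelian group $K$ we have $\ord\Hom(K,E)=(\ord K)^2$. By \eqref{eq:T1} and \eqref{eq:equivariant}, the plain bundle on $M$ has
\[
Z(M,P)=4\ep(1)\,(\ord H_1(M;\Z))^2,
\]
and a twisted bundle has
\[
Z(M,P)=\tfrac14\cdot16m\,(\ord H_1(M;\Z_\rho))^2 .
\]
Full bundles contribute nothing. This gives \eqref{eq:closed}.

Every element $\gamma\ne1$ of $G$ has ordinary trace $0$ on $B$, and $\dim B=4m$. So the plain summand of $Z_R(\Sigma_g)$ has dimension $\frac14\cdot4m\cdot16^g=16^gm$. There are $4^g-1$ twisted bundles on $\Sigma_g$. Since $G/\{\pm1\}$ acts freely on $F$, each of them contributes $8m\dim H^{\mathrm{even}}(T^1(\Sigma_g);\C)$. By Lemma~\ref{surfaces} this is $32m$ for $g=1$ and $16^gm$ for $g\ge2$. Adding up, we obtain \eqref{eq:dimension}.

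Finally, for the plain bundle we have $H^1(T^1(\Sigma_g);\C)=H_1(\Sigma_g;\C)\otimes H^1(E;\C)$. So the plain summand contains
\[
H_1(\Sigma_g;\C)\otimes\bigl(N_1\otimes H^1(E;\C)\bigr)^G .
\]
The second factor is non-zero, because the generator of $G$ has eigenvalues $\pm i$ on both $N_1$ and $H^1(E;\C)$. For the mapping cylinder of a diffeomorphism $\varphi$ with the plain bundle, $U$ is the identity and the correspondence is the graph of $\varphi^*$. Hence $\varphi$ acts on this subspace by $\varphi_*\otimes\id$.
\end{proof}

In particular, Dehn twists along non-separating curves act with infinite order, and $SL(2,\Z)$ acts faithfully on $Z_R(S^1\times S^1)$.

\begin{cor}\label{algebras}
A finite-dimensional commutative complex algebra is isomorphic to $Z(S^2)$ for some TQFT $Z$ if and only if it admits a Frobenius form.
\end{cor}

\begin{proof}
Necessity is standard. Conversely, such an algebra is a product of local Frobenius algebras. We realize the one-dimensional factors by the trivial TQFT and the others by Theorem~\ref{main}. The direct sum of these theories, in the sense of \cite{DJ}, \cite{Sa}, realizes the product.
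\end{proof}

\section{A gluing formula}\label{sec-gluing}

Let $W_1\colon\Sigma_0\to\Sigma_1$ and $W_2\colon\Sigma_1\to\Sigma_2$ be cobordisms, let $W$ be their composition, and let $P$ be a bundle on $W$. In this section the subscripts of $\Sigma$ are labels and not genera.

\begin{thm}\label{gluing}
We have $Z(W,P)=Z(W_2,P)\,Z(W_1,P)$.
\end{thm}

Both sides are tensor products over the components of $W$, so we assume that $W$ is connected. Neither $U(W)$ nor $[W]$ is functorial by itself. We determine the two anomalies in Lemmas \ref{labels} and \ref{connections} and then check that they cancel.

\subsection{The gluing graph}

Let $\Gamma$ be the connected graph whose vertices are the components of $W_1$ and $W_2$ and whose edges are the components of $\Sigma_1$. An edge at a plain vertex is plain. A \emph{cluster} is a component of the subgraph formed by the plain vertices and the edges between them. For a cluster $c$, let $\beta_c$ be its first Betti number, and let $\ell_c$ be the number of edges from $c$ to non-plain vertices. Trivializing $P$ on the vertices of $c$ attaches an element of $G$ to each oriented edge of $c$. Thus every cycle in $c$ has a holonomy.

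We call the gluing \emph{degenerate} if one of the following holds.
\begin{enumerate}
\item[(D1)] Some plain edge joins two non-plain vertices.
\item[(D2)] Some cluster has $\beta_c+\ell_c\ge2$.
\item[(D3)] Some cluster has $\beta_c=1$, and its cycle has holonomy $1$.
\end{enumerate}
If there is a non-plain vertex, then $\ell_c\ge1$ for all clusters, since $\Gamma$ is connected. Hence a non-degenerate gluing has one of three types.
\begin{enumerate}
\item[(I)] All vertices are plain, and $\Gamma$ is a tree.
\item[(II)] All vertices are plain, and $\Gamma$ has exactly one cycle, with holonomy $\gamma\ne1$.
\item[(III)] The non-plain vertices and edges form a non-empty connected subgraph $\Gamma'$. The rest of $\Gamma$ consists of plain trees, each attached to $\Gamma'$ by one edge.
\end{enumerate}
In type III we let $W'\subset W$ be the union of the vertices of $\Gamma'$. In all cases, $v=t(W_1)+t(W_2)$ and $e=t(\Sigma_1)$ denote the numbers of non-plain vertices and edges. Let
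\[
\delta^k\colon T^k(W_1)\times T^k(W_2)\to T^k(\Sigma_1)
\]
be the difference of the restrictions, and let $C^k=\coker\delta^k$.

\begin{lem}\label{cokernel}
The group $C^0$ has positive dimension if and only if the gluing is degenerate. It is trivial in types I and II. In type III it has order $4^{e-v+1}$, provided that $W$ is not full.
\end{lem}

\begin{proof}
On Lie algebras, $\delta^0$ maps a sum of lines indexed by the plain vertices to a sum of lines indexed by the plain edges. This map is a direct sum of blocks. Each edge as in (D1) gives a block $0\to\C$. A cluster with $n$ vertices gives a block $\C^n\to\C^{n-1+\beta_c+\ell_c}$. The kernel of this block consists of the locally constant sections over the cluster which vanish on the $\ell_c$ outer edges. It has dimension $1$ if $\ell_c=0$ and all cycles of $c$ have holonomy $1$, and it is zero otherwise. The cokernel accordingly has dimension $\beta_c$ or $\beta_c+\ell_c-1$. This proves the first claim.

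In types I and II the group $T^0(\Sigma_1)$ is connected, so its finite quotient $C^0$ is trivial.

Consider type III. The factors belonging to plain vertices are mapped isomorphically onto the factors belonging to plain edges. To see this, solve for the vertices of each tree one at a time, starting from the attaching edge. So $C^0$ is the cokernel of the part of $\delta^0$ that belongs to $\Gamma'$. If $W$ is not full, this is a homomorphism from a group of order $4^v$ to a group of order $4^e$. Its kernel is $T^0(W')$, which has order $4$ because $W'$ is connected and twisted.
\end{proof}

\subsection{The two anomalies}

\begin{lem}\label{labels}
We have
\[
U(W_2)\,U(W_1)=\begin{cases}0&\text{if the gluing is degenerate,}\\ \frac14\,U(W)&\text{in type II,}\\ U(W)&\text{in types I and III.}\end{cases}
\]
\end{lem}

\begin{proof}
The composition is obtained by contracting the maps at the vertices of $\Gamma$ along the edges. The contractions are partial traces in the category of super vector spaces, and they may be performed in any order. We use four rules, which follow from the axioms of a commutative Frobenius algebra (see \cite{Ko}) and Lemma~\ref{socle}.
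\begin{itemize}
\item Joining two different spiders along one leg gives a spider, and the insertions multiply.
\item Joining an output of a spider to one of its inputs through $\gamma\in G$ multiplies the insertion by $h_\gamma=\str(\gamma)s$.
\item Feeding $s$ into an input, or applying $\chi$ to an output, multiplies the insertion by $s$.
\item We have $\Sp_{k,l}(s)=s^{\otimes l}\circ\chi^{\otimes k}$.
\end{itemize}
In a cluster $c$, choose a maximal tree and trivialize $P$ over it. Let $\gamma_1,\dots,\gamma_{\beta_c}$ be the holonomies of the remaining edges of $c$. By \eqref{eq:labels}, a non-plain vertex puts $s$ or $\chi$ on each of its plain edges. Therefore the cluster, together with its $\ell_c$ outer edges, contracts to a spider with insertion
\[
\str(\gamma_1)\cdots\str(\gamma_{\beta_c})\;s^{\beta_c+\ell_c}.
\]
This is zero in case (D2) because $s^2=0$. It is zero in case (D3) because $\str(1)=0$. An edge as in (D1) contributes the factor $\chi(s)=0$.

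In type I the cobordism $W$ is plain and the insertion is $1$, so we get $U(W)$.

In type II the composition is $\str(\gamma)\,s^{\otimes l}\circ\chi^{\otimes k}$. The boundary of $W$ is plain, and the holonomy group of $W$ is generated by $\gamma$. So $U(W)=|F(W)|\,s^{\otimes l}\circ\chi^{\otimes k}$. Here $|F(W)|$ is $16m$ for $\gamma=-1$ and $0$ for $\gamma=\pm i$. By \eqref{eq:str}, $|F(W)|=4\str(\gamma)$ in both cases.

In type III each tree becomes a spider with insertion $s$. So it puts $s$ and $\chi$ on its free legs, as \eqref{eq:labels} prescribes for $W$. Contraction along the edges of $\Gamma'$ keeps exactly those families of sections of $P\times_GF$ which agree on these edges. This leaves a sum over $F(W')$. Every section over $W'$ extends uniquely across the trees, so the sum is $U(W)$.
\end{proof}

\begin{lem}\label{connections}
If $C^0$ has positive dimension, then $[W]=0$. If $C^0$ is finite and $W$ is not full, then $[W]=|C^0|\,[W_2][W_1]$.
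\end{lem}

\begin{proof}
The Mayer--Vietoris sequence gives an exact sequence
\[
0\to C^0\to T^1(W)\to\ker\delta^1\to0
\]
and an embedding $C^1\subset T^2(W)$. The elements of $C^0$ and $C^1$ restrict to zero on $W_1$ and $W_2$, and hence on $\partial W$. The first claim therefore follows from Lemma~\ref{correspondences}(a). If $C^0$ and $C^1$ are both finite, the second claim follows from parts (b) and (c) of that lemma.

Suppose that $C^0$ is finite and $C^1$ has positive dimension. Then $[W_2][W_1]=0$ by part (d), and we must show that $[W]=0$. Take coefficients in $P\times_G\C$. This local system is self-dual, since $W$ is not full. The Lie algebra of $C^1$ lies in the kernel of $H^2(W)\to H^2(\partial W)$, so the map $H^2(W,\partial W)\to H^2(W)$ is non-zero. By Poincar\'e--Lefschetz duality its transpose is the map $H^1(W,\partial W)\to H^1(W)$, which is therefore non-zero as well. So $H^1(W)\to H^1(\partial W)$ has a non-zero kernel, and $[W]=0$ by part (a).
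\end{proof}

\subsection{The proof of Theorem~\ref{gluing}}

All maps involved are even, so
\begin{equation}\label{eq:product}
Z(W_2,P)\,Z(W_1,P)=4^{\,t(\Sigma_0)+e-v}\;U(W_2)U(W_1)\otimes[W_2][W_1].
\end{equation}
If the gluing is degenerate, this is zero by Lemma~\ref{labels}, and $Z(W,P)=0$ by Lemmas \ref{cokernel} and \ref{connections}. If $W$ is full, then $U(W)=0$, and both sides vanish by Lemma~\ref{labels}.

In the remaining cases the three lemmas show that \eqref{eq:product} equals $4^{t(\Sigma_0)}\,\lambda\;U(W)\otimes[W]$, where
\[
\lambda=\begin{cases}1&\text{in type I,}\\ \frac14&\text{in type II,}\\ 4^{e-v}\cdot4^{-(e-v+1)}=\frac14&\text{in type III.}\end{cases}
\]
The cobordism $W$ is plain in type I and twisted in types II and III. So $\lambda=4^{-t(W)}$ in each case, and we obtain $Z(W,P)$.\qed

\begin{rem}
The dimension of $W$ was used in two places. One is the duality argument in Lemma~\ref{connections}. The other is Lemma~\ref{surfaces}, where the group of components of $T^1(\Sigma)$ is killed by $2$. The latter fails for $3$--manifolds $\Sigma$, so the argument does not carry over to $4$--dimensional theories.
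\end{rem}

\section{Invariants of Seifert manifolds}\label{sec-invariants}

We now evaluate \eqref{eq:closed} on the two families of Seifert manifolds used in Sect.~\ref{sec-Seifert}.

\begin{thm}\label{RP2}
For every integer $b$,
\[
Z_R(\ns;1\,|\,b)=16\,\ep(1)+m\,b^2+\begin{cases}8m,&b\text{ even},\\0,&b\text{ odd}.\end{cases}
\]
\end{thm}

\begin{proof}
The fundamental group of $M=(\ns;1\,|\,b)$ is $\langle a,h\mid aha^{-1}h,\ a^2h^{\pm b}\rangle$, see \cite{Or}. The sign plays no role, and we take it to be $+$. Abelianizing gives $\ord H_1(M;\Z)=4$.

Let $\rho$ be a surjection onto $\{\pm1\}$. The matrix of Fox derivatives, evaluated at $\rho$, presents $H_1(M;\Z_\rho)\oplus\Z$. The pair $(\rho(a),\rho(h))$ can always be $(-1,1)$. If $b$ is even, it can also be $(1,-1)$ or $(-1,-1)$. The respective matrices, with one row for each relator, are
\[
\begin{pmatrix}0&0\\0&b\end{pmatrix},\qquad
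\begin{pmatrix}2&0\\2&0\end{pmatrix},\qquad
\begin{pmatrix}2&-2\\0&0\end{pmatrix}.
\]
So $\ord H_1(M;\Z_\rho)$ equals $|b|$, $2$ and $2$ in the three cases. Now apply \eqref{eq:closed}.
\end{proof}

\begin{cor}\label{notRT}
The function $Z_R$ on closed connected $3$--manifolds is not a finite linear combination of RT--invariants of complex modular categories. In particular the TQFT $Z_R$ is not a direct sum of RT--theories. It has no extension to $1$--manifolds with values in Cauchy complete $\C$--linear categories.
\end{cor}

\begin{proof}
By Lemma~\ref{periodic}, such a linear combination is bounded on the manifolds $(\ns;1\,|\,b)$. By Theorem~\ref{RP2}, $Z_R$ is not. For the last claim we use the classification in \cite{BDSV}, see also \cite{Li}. It states that a theory extended in this way is a finite direct sum of theories attached to modular categories. Each summand has a one-dimensional space on $S^2$, so the algebra of $S^2$ is semisimple. But $R$ is not semisimple.
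\end{proof}

\rk{A second proof of formula \eqref{eq:dimension}}
In any TQFT we have $\dim Z(\Sigma_g)=Z(\Sigma_g\times S^1)$. So \eqref{eq:dimension} can be recovered from \eqref{eq:closed}, which gives an independent check of the normalizations. Let $\rho$ be a surjection of $\pi_1(\Sigma_g\times S^1)$ onto $\{\pm1\}$. Let $\rho'$ be its restriction to $\Sigma_g$, and let $\eta$ be its value on the fiber. The Wang sequence gives
\[
0\to\coker\bigl(\eta-1\mid H_1(\Sigma_g;\Z_{\rho'})\bigr)\to H_1(\Sigma_g\times S^1;\Z_\rho)\to\ker\bigl(\eta-1\mid H_0(\Sigma_g;\Z_{\rho'})\bigr)\to0 .
\]
Suppose that $\eta=-1$. The outer groups have orders $2^{2g}$ and $1$ if $\rho'$ is trivial. By \eqref{eq:H1surface} they have orders $2^{2g-1}$ and $2$ otherwise. So each of these $4^g$ homomorphisms contributes $16^gm$ to \eqref{eq:closed}.

Suppose that $\eta=1$, so that $\rho'$ is non-trivial. The middle group is infinite for $g\ge2$. For $g=1$ it has order $4$, and there are three such $\rho$. The total is $64^gm$ for $g\ne1$ and $64m+48m$ for $g=1$, in agreement with \eqref{eq:dimension}.

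\begin{rem}
Comparing \eqref{eq:dimension} with Lemma~\ref{Verlinde}, we see that the torus algebra of $Z_R$ has exactly $64m$ one-dimensional factors, all with $w_j=1/64$. The other $48m$ dimensions belong to local factors that are not semisimple, and these are invisible on $\Sigma_g\times S^1$ for $g\ge2$.
\end{rem}

\section{The case of $\C[x]/(x^2)$}\label{sec-case}

For $a\in\C$, give $R=\C[x]/(x^2)$ the Frobenius form with $\ep(1)=a$ and $\ep(x)=1$. Let $Z_a$ be the resulting TQFT. Its state spaces have dimension $2$ in genus $0$, dimension $224$ in genus $1$, and dimension $2^{6g+1}$ in genus $g\ge2$. Formula \eqref{eq:closed} gives
\[
Z_a(S^3)=a,\qquad Z_a(S^1\times S^2)=2,\qquad
Z_a(L(p,q))=\begin{cases}ap^2+2,&p\text{ even},\\ ap^2,&p\text{ odd}.\end{cases}
\]
Let $M$ be obtained by $0$--surgery on a knot $K$. There is one surjection $\rho$, and $H_1(M;\Z_\rho)$ is the Alexander module of $K$ modulo $t+1$. Hence $Z_a(M)=2\det(K)^2$.

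Since $Z_a(S^3)=a$, we obtain the following.

\begin{cor}\label{family}
The TQFTs $Z_a$, $a\in\C$, are pairwise non-isomorphic, and the dimensions of their state spaces do not depend on $a$. Every complex number is the invariant of $S^3$ in some TQFT.\qed
\end{cor}

This is in sharp contrast with modular categories. They admit no deformations and are defined over number fields \cite{ENO}, and only finitely many have a given rank \cite{BNRW}. The rank is the dimension of the state space of the torus. Corollary~\ref{family} shows that all three statements fail for TQFTs in the sense of Atiyah.

\begin{rem}
The construction works without change over any field of characteristic zero, for local Frobenius algebras with that residue field. For instance, $Z_a$ is defined over $\mathbb Q$ when $a$ is rational. Our results say nothing about unitary theories, or about theories in which $Z(S^2)$ is semisimple. Nor do they exclude an extension of $Z_R$ to circles with values in a derived or differential graded target.
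\end{rem}

\section{Appendix: the sum over bundles}\label{sec-appendix}

The following construction is standard for ordinary vector spaces \cite{FQ}, \cite{SW}. We include the proof because we need it for super vector spaces.

Let $\mathcal G$ be a groupoid with finitely many isomorphism classes and finite automorphism groups. For a vector-valued function $f$ on its isomorphism classes, put
\[
\int_{\mathcal G}f=\sum_{[x]}\frac{f(x)}{|\Aut x|}.
\]
Let $\pi\colon\mathcal G\to\mathcal H$ be a functor of such groupoids, and let $\mathcal G_y$ be the groupoid of pairs $(x,\ \pi(x)\cong y)$. If $\pi(x)\cong y$, the orbit--stabilizer formula shows that the pairs lying over $[x]$ have total weight $|\Aut y|/|\Aut x|$. Hence
\begin{equation}\label{eq:Fubini}
\int_{\mathcal G}f=\int_{y\in\mathcal H}\int_{\mathcal G_y}f .
\end{equation}

\begin{lem}\label{orbifold}
Suppose that we are given finite-dimensional super vector spaces $V(\Sigma,P)$ for closed surfaces with bundles, and even maps $Z(W,P)$ for cobordisms with bundles. Assume that they are natural with respect to diffeomorphisms and bundle isomorphisms, that they take disjoint unions to tensor products compatibly with the symmetry, that they take product cylinders to identities, and that they are compatible with gluing. Then there is a symmetric monoidal functor from the oriented cobordism category to super vector spaces which satisfies \eqref{eq:states}.
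\end{lem}

\begin{proof}
Let $Z(\Sigma)$ be the space of families $u=(u_P)$, with $u_P\in V(\Sigma,P)$, which are compatible with all bundle isomorphisms. Thus $Z(\Sigma)\cong\bigoplus_{[P]}V(\Sigma,P)^{\Aut P}$.

Let $W\colon\Sigma_0\to\Sigma_1$ be a cobordism and $Q$ a bundle on $\Sigma_1$. Let $\cP(W,Q)$ be the groupoid of pairs consisting of a bundle $P$ on $W$ and an isomorphism $\phi\colon P|_{\Sigma_1}\to Q$. Define
\begin{equation}\label{eq:sum}
(Z(W)u)_Q=\int_{(P,\phi)\in\cP(W,Q)}\phi_*\,Z(W,P)\,u_{P|\Sigma_0}.
\end{equation}
By naturality the integrand depends only on the isomorphism class of $(P,\phi)$, and the resulting family is compatible with isomorphisms of $Q$. For a cylinder, $\cP(W,Q)$ is equivalent to a point, so $Z(W)$ is the identity.

Let $W$ be the composition of $W_1$ and $W_2$ along a surface $\Sigma$, and consider the restriction functor $\cP(W,Q)\to\cP(W_2,Q)$. Gluing of bundles shows that its fiber over $(P_2,\phi)$ is equivalent to $\cP(W_1,P_2|_\Sigma)$. So \eqref{eq:Fubini} and compatibility with gluing give $Z(W)=Z(W_2)Z(W_1)$.

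The groupoid of bundles on a disjoint union is the product of the groupoids of the pieces. Hence the spaces $Z(\Sigma)$ and the maps \eqref{eq:sum} are multiplicative, compatibly with the symmetry. Finally, a bundle on a connected manifold has automorphism group $G$, which gives \eqref{eq:states}.
\end{proof}

\end{document}
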